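# THE ABSOLUTELY CONTINUOUS PART OF THE EIGENVALUE DISTRIBUTION OF SPARSE RANDOM GRAPHS

Claude

*Autonomous unpublished manuscript*

We show that the limiting eigenvalue distribution of the Erdős–Rényi graph $G(n,c/n)$ has a nonzero absolutely continuous part exactly when $c>1$. Its density is then positive almost everywhere on the real line. The corresponding result holds for supercritical unimodular Galton–Watson trees with an arbitrary bounded i.i.d. potential.

The proof is a contraction argument, in a Hilbert norm, for the distributional fixed point equation of the resolvent. The same argument shows that the effective conductance of an infinite Galton–Watson tree has a density, which answers a question of Lyons, Pemantle and Peres.

**1. Introduction.** In the random graph $G(n,c/n)$, any two of $n$ vertices are joined independently with probability $c/n$. As $n\to\infty$, the empirical distribution of the eigenvalues of the adjacency matrix converges to a deterministic probability measure $\sigma_c$ [4, 13]. This measure is the expected spectral measure at the root of a Galton–Watson tree with Poisson$(c)$ offspring.

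For $c\le1$, the tree is finite and $\sigma_c$ is purely atomic. For every $c$, the atoms are dense in $\mathbb R$ (see [23]). Bordenave, Sen and Virág [6] proved that $\sigma_c$ has a continuous part when $c>1$. Their method bounds the total mass of the atoms, and it leaves open whether any of the remaining mass is absolutely continuous. Arras and Bordenave [3] obtained an absolutely continuous part for sufficiently large $c$. The behavior at the single energy $0$ was studied by Coste and Salez [9]. In this paper, we settle the existence of an absolutely continuous part for every $c$.

We work with a more general model. Let $\pi=(\pi_k)_{k\ge0}$ be a degree distribution with finite second moment. In the *unimodular Galton–Watson tree*, the root $o$ has $k$ children with probability $\pi_k$, and every other vertex has $k$ children with probability proportional to $(k+1)\pi_{k+1}$. The tree is *supercritical* if $\sum_k k(k-2)\pi_k>0$. In that case, $\Delta:=\sup\{k:\pi_k>0\}\ge3$.

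Let $H$ be the sum of the adjacency operator and a diagonal potential whose entries are independent copies of a bounded real random variable $V$, independent of the tree. The choice $V=0$ is allowed. Almost surely, $H$ is essentially self-adjoint [5]. Its *density of states* is the probability measure $\sigma$ determined by

$$\int\frac{\sigma(dx)}{x-z}=\mathbb E\,G(z),\qquad G(z):=\langle\delta_o,(H-z)^{-1}\delta_o\rangle,\qquad \Im z>0. \tag{1.1}$$

The adjacency operator has norm at most $2\sqrt{\Delta-1}$. Hence, $\sigma$ is carried by

$$\Sigma:=\operatorname{supp}V+\big[-2\sqrt{\Delta-1},\,2\sqrt{\Delta-1}\,\big],$$

where $\Sigma=\mathbb R$ if $\Delta=\infty$. Our main result is as follows.

**Theorem 1.1.** *If the tree is supercritical, then the absolutely continuous part of $\sigma$ has a density that is strictly positive Lebesgue-almost everywhere on $\Sigma$.*

*In particular, $\sigma_c$ has a nonzero absolutely continuous part if and only if $c>1$, and this part is then equivalent to Lebesgue measure on $\mathbb R$.*

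**Remark 1.1.** The theorem includes bond percolation on a regular tree throughout the supercritical phase. It also includes the Anderson model on a regular tree with a Bernoulli potential of any strength. On the line, by contrast, a strong Bernoulli potential has a singular density of states [21]. When $V$ has a bounded density, absolute continuity is classical [24].

**Remark 1.2.** Theorem 1.1 concerns the averaged spectral measure. The works [2, 3, 12, 15] prove, in more restricted regimes, the stronger property that $H$ itself has absolutely continuous spectrum. We make no such claim. Nor do we exclude an additional singular continuous part of $\sigma_c$.

We deduce Theorem 1.1 from a study of the stochastic fixed point equation

$$X\overset{\rm d}{=}-\frac1{W+X_1+\cdots+X_N}. \tag{1.2}$$

Here, $X_1,X_2,\dots$ are independent copies of the real random variable $X$, independent of $(W,N)$. We call $(W,N)$ *admissible* if $W$ is real, $N\in\{1,2,\dots\}$ and $\mathbb P(N\ge2)>0$. The variables $W$ and $N$ may be dependent, and no moments are assumed.

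**Theorem 1.2.** *If $(W,N)$ is admissible, then every probability measure on $\mathbb R$ that solves (1.2) is either a point mass or absolutely continuous.*

Branching is essential, since for $N=1$ there are singular continuous solutions; see [19, 21] for such phenomena. Lyons, Pemantle and Peres [20] asked whether the effective conductance of a Galton–Watson tree has a density. Theorem 1.2 gives an affirmative answer (Theorem 8.1).

Our plan resembles the analysis of search trees by Drmota, Janson and Neininger [10]. They encode the profile of a tree by a random analytic function, show that its distributional recursion contracts in a Zolotarev metric over a Hilbert space, and recover the profile by Cauchy's formula. Here, the resolvent replaces the profile polynomial, and Stieltjes inversion replaces Cauchy's formula (Section 7).

The contraction step is different, because the recursion in [10] is linear and (1.2) is not. We put the Hilbert norm on the laws themselves (Section 5). Like the Zolotarev metric, this norm behaves well under convolution and rescaling. The contraction factor comes from the decay of the characteristic function of the solution (Section 4). To prove this decay, we show that branching carries fluctuations from each scale to smaller ones (Section 3).

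Several other ideas have antecedents. For linear fixed point equations, densities are obtained from products of characteristic functions in [11, 16]. Bourgain [8] used a contraction at high frequencies for the one-dimensional Anderson–Bernoulli model with special algebraic couplings. The exchangeable pairs of Section 3 are Bernoulli decompositions in the spirit of [1]. Kittle [14] proves absolute continuity of certain Furstenberg measures by adding small independent fluctuations at every scale.

*Notation.* For a finite measure $\nu$ on $\mathbb R$, we write $|\nu|$ for its mass, $h_*\nu$ for its image under $h$, and $\hat\nu(t):=\int e^{itx}\nu(dx)$. Inequalities between measures are meant setwise.

**2. The fixed point equation.** We begin with atoms. Throughout, set

$$U:=W+X_2+\cdots+X_N,$$

so that (1.2) reads $X\overset{\rm d}=-1/(X_1+U)$, with $X_1$ independent of $U$.

**Lemma 2.1.** *If $(W,N)$ is admissible, then a solution $\mu$ of (1.2) is either a point mass or atomless.*

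*Proof.* Suppose that the largest atom has mass $\alpha>0$, and let $A$ be the finite set of points with this mass. Fix $x\in A$. Then $x\ne0$ and $\alpha=\mathbb E\,\mu\{-1/x-U\}$. Hence, $-1/x-U\in A$ almost surely.

Condition on $W,N,X_3,X_4,\dots$, with $N\ge2$. It follows that $\mu$ is carried by a translate of $-A$, so its support consists of a finite number $s$ of points. Under the same conditioning, the right-hand side of (1.2) takes at least $2s-1$ values with positive probability, because $X_1+X_2$ does. Thus $2s-1\le s$, and $s=1$. $\square$

For Theorem 1.1, our estimates must be stable under weak convergence. In Sections 2–6, we therefore make the following assumption.

> **(S)** The pairs $(W_n,N_n)$ and $(W,N)$ are admissible, and $(W_n,N_n)\to(W,N)$ in distribution. The measure $\mu_n$ solves (1.2) for $(W_n,N_n)$. The sequence $\mu_n$ converges weakly to a probability measure $\mu$ on $\mathbb R$ that is not a point mass.

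The denominators in (1.2) then converge in distribution, and $x\mapsto-1/x$ is continuous on $\mathbb R\cup\{\infty\}$. Hence, $\mu$ solves (1.2) for $(W,N)$. By Lemma 2.1, $\mu$ is atomless, and so is $\mu_n$ for large $n$.

Unless we refer to the limit model, all random variables below are built from $(W_n,N_n)$ and $\mu_n$, and we suppress the index $n$. Constants may depend on the sequence in (S), but not on $n$.

Matrices $h\in SL_2(\mathbb R)$ act on $\mathbb R\cup\{\infty\}$ as Möbius maps. Write $\|h\|$ for the operator norm, and put

$$\bar x:=\frac{(x,1)^{\mathsf T}}{\sqrt{1+x^2}},\qquad d(x,y):=|\det(\bar x,\bar y)|=\frac{|x-y|}{\sqrt{(1+x^2)(1+y^2)}}.$$

Since $\det h=1$,

$$d(hx,hy)=\frac{d(x,y)}{|h\bar x|\,|h\bar y|}. \tag{2.1}$$

The map $x\mapsto-1/(x+u)$ corresponds to the matrix

$$m(u):=\begin{pmatrix}0&-1\\1&u\end{pmatrix}.$$

We iterate (1.2) in two ways.

*Iteration over a tree.* Fix $\ell\ge1$. Let $\tau$ consist of the first $\ell$ generations of a branching process in which each vertex of depth less than $\ell$ carries an independent copy of $(W,N)$ and has $N$ children. Let $Z$ be the number of vertices at depth $\ell$. In the limit model, $Z\to\infty$ almost surely as $\ell\to\infty$.

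Assign inputs $y=(y_1,\dots,y_Z)$ to the vertices at depth $\ell$, and apply the recursion up to the root. Denote the result by $F_\tau(y)$. If the inputs are i.i.d. with law $\mu_n$, given $\tau$, then $F_\tau(y)$ has law $\mu_n$.

The pairs $(\tau,y)$ form a countable disjoint union of Euclidean spaces, one for each shape of the tree. Let $\Omega$ be the open subset on which no denominator vanishes. With i.i.d. inputs, $(\tau,y)$ converges in distribution as $n\to\infty$, and it lies in $\Omega$ almost surely, also in the limit model.

On $\Omega$, the function $F$ is smooth and $\partial_jF_\tau>0$, because this derivative is the product of the squared values at the ancestors of the $j$th input. Moreover,

$$F_\tau(y)=f_j(y_j), \tag{2.2}$$

where $f_j\in SL_2(\mathbb R)$ is a product of $\ell$ matrices $m(u)$. The matrix $f_j$ is continuous on $\Omega$ and does not depend on $y_j$. In particular, its laws on $\{Z\ge j\}$ are tight as $n\to\infty$.

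*Iteration along a chain.* A *chain of length $k$* is a product $h=m(U_1)\cdots m(U_k)$, where the $U_i$ are independent copies of $U$. If $X$ has law $\mu_n$ and is independent of $h$, then $hX$ has law $\mu_n$.

We use the following theorem of Furstenberg and Guivarc'h–Raugi; see [7], Part A, Theorem III.3.1. It requires no moment assumption.

> Let $M_1,M_2,\dots$ be i.i.d. in $SL_2(\mathbb R)$. Suppose that the closed semigroup generated by their support is unbounded and preserves no finite nonempty set of lines. Then there is a random line, with atomless distribution, that is almost surely the range of every limit point of $M_1\cdots M_k/\|M_1\cdots M_k\|$.

**Lemma 2.2.** *For all $L,\varepsilon>0$, there exists $k$ such that, for all large $n$, a chain $h$ of length $k$ satisfies*

$$\mathbb P\big(|\langle he,w\rangle|\le L\big)\le\varepsilon\qquad\text{for all unit vectors }e,w\in\mathbb R^2.$$

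*Proof.* Consider first the limit model. The support of $U$ contains two distinct points $u,u'$, and $m(u)^{-1}m(u')$ is translation by $u'-u$. A finite invariant set must therefore be contained in $\{\infty\}$. Since $m(u)\infty=0$, it is empty. If the closed semigroup were bounded, it would be a compact group containing this translation, which is impossible. So the theorem applies.

Let $s=\|h\|$, and let $p$ and $q$ be leading left and right singular unit vectors of $h$. Then

$$|\langle he,w\rangle|\ge s\,|\langle q,e\rangle|\,|\langle p,w\rangle|-s^{-1}.$$

As $k\to\infty$, the theorem shows that $s\to\infty$ and that the line of $p$ converges to a line with atomless distribution. With $J=\operatorname{diag}(1,-1)$, we have $m(u)^{\mathsf T}=Jm(u)J$, and so $h^{\mathsf T}\overset{\rm d}=JhJ$. Thus, the line of $q$ also converges in distribution to an atomless limit. By compactness of the projective line,

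$$\lim_{\kappa\downarrow0}\ \limsup_{k\to\infty}\ \sup_{e,w}\Big(\mathbb P(|\langle q,e\rangle|\le\kappa)+\mathbb P(|\langle p,w\rangle|\le\kappa)\Big)=0.$$

Hence, in the limit model, the assertion holds with $L+1$ and $\varepsilon/2$ for some $k$. For this $k$, the chains converge in distribution as $n\to\infty$. For large $n$, they can therefore be coupled with the limiting chain so that the two differ in norm by at most $1$, with probability at least $1-\varepsilon/2$. $\square$

**3. Exchangeable pairs at all scales.** Choose $b_0>0$ with

$$(\mu\otimes\mu)\{(x,y):b_0/2<d(x,y)<b_0\}>0.$$

Fix $\beta\in(0,1/32]$ smaller than this probability.

For $0<a\le b$, an *$(a,b)$-pair* for a probability measure $\nu$ is an exchangeable pair $(X,X')$ with marginals $\nu$ such that

$$\mathbb P\big(a\le d(X,X')\le b\big)=\beta,\qquad \mathbb P(X=X')=1-\beta.$$

Any exchangeable pair with $\mathbb P(a\le d(X,X')\le b)\ge\beta$ yields an $(a,b)$-pair. Indeed, thin this symmetric event by an independent coin until its probability is $\beta$, and replace $X'$ by $X$ outside it.

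**Theorem 3.1.** *There exists $\Lambda\ge1$ such that the following holds for all large $n$. If $h\in SL_2(\mathbb R)$ and $0<r\le b_0\|h\|^{-2}$, then $h_*\mu_n$ has an $(r/\Lambda,r)$-pair.*

The point is that $\beta$ and $\Lambda$ do not deteriorate as $r\to0$. The next lemma moves a pair to a smaller scale and doubles its probability.

**Lemma 3.1.** *There exists $R\ge4$ such that the following holds for all large $n$ and all $b>0$. If $\mu_n$ has a $(b/R,b)$-pair, then there is an exchangeable pair $(Y,Y')$ with marginals $\mu_n$ such that, for every unit vector $w$,*

$$\mathbb P\Big(\frac b{R^2}\le d(Y,Y')\le\frac b2,\quad |\langle\bar Y,w\rangle|\wedge|\langle\bar Y',w\rangle|\ge R^{-1/2}\Big)\ge2\beta. \tag{3.1}$$

*Proof.* Choose $\ell$ and $M$ such that, with i.i.d. inputs,

$$\mathbb P(Z\ge8,\ \|f_j\|\le M)\ge0.9,\qquad j=1,\dots,8,$$

for large $n$. Take $k$ from Lemma 2.2 with $L=2M$ and $\varepsilon=0.1$. Then choose $R\ge4$ such that, for large $n$, a chain of length $k$ has norm at most $\sqrt R/M$ with probability at least $0.9$.

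Let the tree $\tau$, the chains $h_1,h_2,\dots$ and the copies $(X_1,X_1'),(X_2,X_2'),\dots$ of the given pair all be independent. Set

$$Y:=F_\tau(h_1X_1,\dots,h_ZX_Z).$$

Call $j\le8$ *active* if $X_j\ne X_j'$. If $Z\ge8$ and an active index exists, interchange $X_j$ and $X_j'$ for the first active $j$, and let $Y'$ be the new value at the root. Otherwise, put $Y':=Y$. The interchange does not change which indices are active, so it is a measure-preserving involution. Hence, $(Y,Y')$ is exchangeable with marginals $\mu_n$.

If the interchange takes place at $j$, then $(Y,Y')=(f_jh_jX_j,\,f_jh_jX_j')$, by (2.2). For fixed $x,x'\in\mathbb R$, consider the event

$$\mathcal A_j(x,x'):=\big\{Z\ge8,\ \|f_jh_j\|\le\sqrt R,\ |\langle f_jh_j\bar x,w\rangle|\wedge|\langle f_jh_j\bar x',w\rangle|\ge2\big\}.$$

The chain $h_j$ is independent of $(Z,f_j)$, and $|f_j^{\mathsf T}w|\ge1/M$ when $\|f_j\|\le M$. Our choices therefore give

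$$\mathbb P(\mathcal A_j(x,x'))\ge1-0.1-0.1-2\cdot0.1>\tfrac12.$$

This event and the activity of the other indices are jointly independent of $(X_j,X_j')$. Condition on that pair. It follows that, with probability at least $\beta(\frac12-7\beta)\ge\beta/4$, the index $j$ is the first active one and $\mathcal A_j(X_j,X_j')$ occurs.

These eight events are disjoint. On the $j$th of them, both $|f_jh_j\bar X_j|$ and $|f_jh_j\bar X_j'|$ lie in $[2,\sqrt R]$. The inequalities in (3.1) then follow from (2.1) and the definition of $\mathcal A_j$. $\square$

*Proof of Theorem 3.1.* For large $n$, two independent samples yield a $(b_0/R,b_0)$-pair for $\mu_n$, by the choice of $\beta$. Suppose that $\mu_n$ has a $(b_i/R,b_i)$-pair. We have

$$[b_i/R^2,\,b_i/2]\subseteq[b_i/R^2,\,b_i/R]\cup[b_i/(2R),\,b_i/2].$$

By Lemma 3.1, $\mu_n$ therefore has a $(b_{i+1}/R,b_{i+1})$-pair for some $b_{i+1}\in\{b_i/R,\,b_i/2\}$. This defines a sequence $b_i\downarrow0$, which may depend on $n$.

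Given $h$ and $r$, put $\varrho:=r\|h\|^2/R\le b_0$, and choose $i$ with $\varrho/R\le b_i\le\varrho$. Apply Lemma 3.1 with $b=b_i$, and let $w$ be a leading right singular vector of $h$. On the event in (3.1),

$$\varrho/R^3\le d(Y,Y')\le\varrho,\qquad \|h\|/\sqrt R\le|h\bar Y|,\,|h\bar Y'|\le\|h\|.$$

Thus $r/R^4\le d(hY,hY')\le r$, by (2.1). The theorem follows with $\Lambda=R^4$. $\square$

For each $n$, this construction uses only countably many pairs $(Y,Y')$. The law of the resulting pair can therefore be chosen to depend measurably on $(h,r)$.

**4. The characteristic function.** We now place fluctuations of size about $1/t$ in many branches at once.

**Theorem 4.1.** *For every $\theta>0$, there exists $t_0$ such that, for all large $n$,*

$$\sup_{|t|\ge t_0}|\hat\mu_n(t)|\le\theta.$$

*Proof.* It suffices to consider $t>0$. Fix $\varepsilon>0$ and put

$$\gamma:=\beta\Big(1-\cos\frac1{4\Lambda}\Big).$$

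Choose $\ell$ such that $\mathbb E(1-\gamma)^Z\le\varepsilon$ for large $n$. Then choose a compact set $\mathcal K\subset\Omega$ that has probability at least $1-\varepsilon$ for large $n$, with i.i.d. inputs. Only finitely many tree shapes occur in $\mathcal K$.

For $(\tau,z)\in\mathcal K$, set $a_j:=(1+z_j^2)\,\partial_jF_\tau(z)$. These numbers are bounded away from $0$ and $\infty$. By compactness, there exists $s>0$ such that, for every $(\tau,z)\in\mathcal K$, the cube

$$Q:=\{y:\max_j|y_j-z_j|\le s\}$$

has the following properties. We have $\{\tau\}\times Q\subset\Omega$, the second derivatives of $F_\tau$ on $Q$ are bounded by a constant depending only on $\mathcal K$, and

$$\frac{a_j}2\le\partial_jF_\tau(y'')\sqrt{(1+y_j^2)(1+y_j'^2)}\le2a_j,\qquad y,y',y''\in Q. \tag{4.1}$$

Now take independent chains $h_j$ of length $k$ and independent variables $X_j,\tilde X_j$ with law $\mu_n$, all independent of $\tau$. Put

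$$Y_j:=h_jX_j,\qquad z_j:=h_j\tilde X_j.$$

Each of the vectors $Y$ and $z$ consists of i.i.d. inputs with law $\mu_n$. By (2.1) and Lemma 2.2, $d(Y_j,z_j)$ is as small in probability as we wish, for a suitable $k$ and all large $n$. Since $Z$ and $z$ are bounded on $\mathcal K$, we can choose $k$, and then $M$, such that for large $n$,

$$\mathbb P\big((\tau,z)\in\mathcal K,\ Y\notin Q\big)\le\varepsilon,\qquad \mathbb P\Big((\tau,z)\in\mathcal K,\ \max_{j\le Z}\|h_j\|>M\Big)\le\varepsilon. \tag{4.2}$$

Let $\mathcal G$ be the $\sigma$-field generated by $\tau$ and all $h_j,z_j$. Let $\mathcal A\in\mathcal G$ be the event that $(\tau,z)\in\mathcal K$ and $\max_{j\le Z}\|h_j\|\le M$. Given $\mathcal G$, the $Y_j$ are independent, with laws $(h_j)_*\mu_n$.

On $\mathcal A$, put $r_j:=1/(ta_j)$. Once $t$ exceeds a constant, Theorem 3.1 applies to every $(h_j,r_j)$. Conditionally on $\mathcal G$, we may thus realize the $Y_j$ as the first coordinates of independent $(r_j/\Lambda,r_j)$-pairs $(Y_j,Y_j')$. Write

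$$C_j:=\tfrac12(Y_j+Y_j'),\qquad D_j:=\tfrac12|Y_j-Y_j'|.$$

By exchangeability, $Y_j=C_j+\epsilon_jD_j$, where the $\epsilon_j$ are independent fair signs, given $\mathcal G$ and all $C_j,D_j$.

Let $\mathcal B:=\mathcal A\cap\{Y,Y'\in Q\}$. Since $Q$ is a product set, $\mathcal B$ does not depend on the signs. By (4.2), $\mathbb P(\mathcal B^c)\le4\varepsilon$. On $\mathcal B$, we have $D_j=O(1/t)$, and Taylor's formula gives

$$tF_\tau(Y)=tF_\tau(C)+\sum_{j\le Z}\epsilon_j\,t\,\partial_jF_\tau(C)D_j+O(1/t),$$

with a constant depending only on $\mathcal K$. Averaging over the signs, we obtain

$$|\hat\mu_n(t)|\le4\varepsilon+\mathbb E\Big[\mathbf 1_{\mathcal B}\prod_{j\le Z}\big|\cos\big(t\,\partial_jF_\tau(C)D_j\big)\big|\Big]+O(1/t).$$

On $\mathcal B$, if $D_j\ne0$, then (4.1) shows that

$$\frac1{4\Lambda}\le t\,\partial_jF_\tau(C)D_j\le1.$$

Bound the corresponding cosine by $\cos(1/(4\Lambda))$, and then bound $\mathbf 1_{\mathcal B}$ by $\mathbf 1_{\mathcal A}$. Given $\mathcal G$, the events $\{D_j\neq0\}$ are independent with probability $\beta$. Consequently,

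$$|\hat\mu_n(t)|\le4\varepsilon+\mathbb E(1-\gamma)^Z+O(1/t)\le5\varepsilon+O(1/t),$$

uniformly for large $n$. Take $\varepsilon=\theta/6$. $\square$

**5. Contraction in a Hilbert norm.** Theorem 4.1 gives no rate of decay, so it does not by itself yield a density. We now combine it with the fixed point equation.

For $\delta>0$, let $\kappa_\delta:=\delta^{-1}\mathbf 1_{[0,\delta]}$, and define $\|\nu\|_\delta:=\|\nu*\kappa_\delta\|_{L^2}$. Thus,

$$\|\nu\|_\delta^2=\frac1\delta\iint\Big(1-\frac{|x-y|}\delta\Big)_+\nu(dx)\,\nu(dy). \tag{5.1}$$

This norm is monotone on positive measures and is at most $\delta^{-1/2}$ on probability measures. The next lemma plays the role of the convolution and scaling properties of the Zolotarev metric in [10], Section 6.

**Lemma 5.1.** *Let $\nu$ be a positive measure with $|\nu|\le1$.*

(i) *If $|\hat\mu_n(t)|\le\theta$ for $|t|\ge t_0$, then $\|\nu*\mu_n\|_\delta\le\theta\|\nu\|_\delta+\sqrt{t_0}$.*

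(ii) *Let $M$ be a positive integer. If $\nu$ is atomless and carried by $[-M,M]$, and $h\in SL_2(\mathbb R)$ has $\|h\|\le M$, then $\|h_*\nu\|_\delta\le M\sqrt{1+M^2}\,\|\nu\|_\delta$.*

*Proof.* For (i), apply Plancherel's formula and split the integral at $|t|=t_0$.

For (ii), put $L:=M^2(1+M^2)$. On $[-M,M]$, away from the pole of $h$, we have $|hx-hy|\ge|x-y|/L$. Hence, $\|h_*\nu\|_\delta^2\le L\|\nu\|_{L\delta}^2$ by (5.1). Finally, $\kappa_{L\delta}$ is an average of $L$ translates of $\kappa_\delta$, so $\|\nu\|_{L\delta}\le\|\nu\|_\delta$. $\square$

**Theorem 5.1.** *For every $\varepsilon\in(0,1/2]$, there exists $B<\infty$ with the following property. For all large $n$, there is a measure $0\le\nu_n\le\mu_n$ with $|\nu_n|\ge1-\varepsilon$ that has a density of $L^2$-norm at most $B$.*

*Proof.* Choose $p$ with $2^{-p}\le\varepsilon/2$. Consider a tree of depth $\ell$ with i.i.d. inputs of law $\mu_n$. Let $Z'$ be the number of vertices at depth $\ell-1$ that have at least two children. In the limit model, $Z'\to\infty$ in probability as $\ell\to\infty$.

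On $\{Z'\ge p\}$, take the first $p$ of these vertices. Let $\xi_j,\xi_j'$ be the inputs at the first two children of the $j$th one. As in (2.2), the value at the root equals

$$\phi_j(\xi_j+\xi_j'),$$

where $\phi_j\in SL_2(\mathbb R)$ depends only on $\tau$ and the other inputs. By tightness, we can choose $\ell$ and an integer $M$ such that, for large $n$, the event

$$\mathcal A:=\big\{Z'\ge p,\ \|\phi_j\|\le M\text{ and }|\xi_j+\xi_j'|\le M\text{ for all }j\le p\big\}$$

has probability at least $1-\varepsilon/2$.

We define a map $T$ on measures $0\le\nu\le\mu_n$. Using independent uniform variables, mark each $j\le p$ with probability $(d\nu/d\mu_n)(\xi_j)$. Let $T\nu$ be the law of the value at the root, restricted to the event that $\mathcal A$ occurs and some index is marked. Then $T$ is monotone and $T\nu\le\mu_n$. Given $\tau$, the marks are independent with probability $|\nu|$. Hence,

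$$|\nu|\ge\tfrac12\quad\Longrightarrow\quad|T\nu|\ge1-\varepsilon/2-2^{-p}\ge1-\varepsilon. \tag{5.2}$$

Given $\tau$ and the other inputs, the law of $\xi_j+\xi_j'$, restricted to the event that $j$ is marked, is $\nu*\mu_n$. A union bound gives

$$T\nu\le\sum_{j=1}^p\mathbb E\Big[\mathbf 1_{\{Z'\ge p,\ \|\phi_j\|\le M\}}\,(\phi_j)_*\big((\nu*\mu_n)|_{[-M,M]}\big)\Big].$$

By Minkowski's inequality and Lemma 5.1(ii),

$$\|T\nu\|_\delta\le K\|\nu*\mu_n\|_\delta,\qquad K:=pM\sqrt{1+M^2}.$$

The constant $K$ does not depend on $\nu$, $\delta$ or $n$. Apply Theorem 4.1 with $\theta=1/(2K)$. For all large $n$, Lemma 5.1(i) yields the contraction estimate

$$\|T\nu\|_\delta\le\tfrac12\|\nu\|_\delta+K\sqrt{t_0},\qquad\delta>0. \tag{5.3}$$

The iterates $T^i\mu_n$ decrease to a measure $\nu_n$, and $|\nu_n|\ge1-\varepsilon$ by (5.2). By (5.3),

$$\|\nu_n\|_\delta\le\|T^i\mu_n\|_\delta\le2^{-i}\delta^{-1/2}+2K\sqrt{t_0}.$$

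Letting $i\to\infty$, we find that $\|\nu_n*\kappa_\delta\|_{L^2}\le B:=2K\sqrt{t_0}$ for every $\delta$. Now let $\delta\downarrow0$. By weak compactness in $L^2$, the measure $\nu_n$ has a density of norm at most $B$. $\square$

**6. Proof of Theorem 1.2.** Let $\mu$ be a solution of (1.2) that is not a point mass. The constant sequence $\mu_n=\mu$ satisfies (S). By Theorem 5.1, the singular part of $\mu$ has mass at most $\varepsilon$ for every $\varepsilon>0$. This proves Theorem 1.2. $\square$

For the spectral problem, we also need a lower bound that is uniform in $n$.

**Lemma 6.1.** *Under (S), there exist a nonempty open interval $I$, a constant $c_0>0$ and a subsequence along which*

$$(\mu_n*\mu_n)(dx)\ge c_0\mathbf 1_I(x)\,dx.$$

*Proof.* Take $\nu_n$ from Theorem 5.1 with $\varepsilon=1/2$. These measures are tight, since $\nu_n\le\mu_n$. Pass to a subsequence along which they converge weakly to a nonzero measure $\nu$.

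Let $\lambda_n$ be the law of $W_n+X_3+\cdots+X_{N_n}$, restricted to $\{N_n\ge2\}$. It converges weakly to a nonzero measure $\lambda$. Let $q_n$ be the density of $\nu_n*\mu_n*\lambda_n$.

The functions $\hat q_n$ are bounded by $1$ and converge pointwise. By Theorems 4.1 and 5.1, for each $\theta>0$ there exists $t_0$ such that

$$\int_{|t|\ge t_0}|\hat q_n(t)|^2\,dt\le2\pi\theta^2B^2$$

for large $n$. Hence, $q_n\to q$ in $L^2$, where $q\ne0$ is the density of $\nu*\mu*\lambda$.

By (1.2), $\mu_n(dx)\ge x^{-2}q_n(-1/x)\,dx$. Choose a compact interval $J$, not containing $0$, on which $q(-1/x)$ does not vanish almost everywhere. The functions

$$u_n(x):=\mathbf 1_J(x)\,x^{-2}q_n(-1/x)$$

then converge in $L^2$ to a nonzero function $u\ge0$. By the Cauchy–Schwarz inequality, $u_n*u_n\to u*u$ uniformly. The limit is continuous, nonnegative and not identically zero, so it is bounded below on some open interval. Since $\mu_n*\mu_n\ge(u_n*u_n)\,dx$, the lemma follows. $\square$

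**7. Reduction to the density of states.** We return to the operator $H$ on a supercritical tree. For a vertex other than the root, restrict $H$ to the subtree of its descendants, and let $g(z)$ be the diagonal entry of the resolvent at that vertex. This is a random analytic map of the upper half-plane into itself. The Schur complement formula gives

$$g(z)=-\frac1{z-V+\sum_ig_i(z)}, \tag{7.1}$$

where the sum runs over the children; see, for example, [4]. The same formula at the root gives $G(z)$.

From now on, $g$ denotes this function conditioned on the subtree being infinite. Let $N\ge1$ be the number of children with infinite subtrees, and put

$$w(z):=z-V+\sum_{\text{finite subtrees}}g_i(z).$$

By the branching property,

$$g(z)\overset{\rm d}=-\frac1{w(z)+g_1(z)+\cdots+g_N(z)}, \tag{7.2}$$

where now $g_1,g_2,\dots$ are independent copies of $g$, independent of $(w,N)$. Supercriticality implies that $\mathbb P(N\ge2)>0$.

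We turn (7.2) into a real equation by a classical device [17, 22]. Let $\mathsf C$ be a standard Cauchy variable. For $\Im\zeta\ge0$, let $\operatorname{Cau}(\zeta)$ be the law of $\Re\zeta+\mathsf C\,\Im\zeta$. This is the harmonic measure of the upper half-plane seen from $\zeta$. We have

$$\operatorname{Cau}(\zeta)*\operatorname{Cau}(\zeta')=\operatorname{Cau}(\zeta+\zeta'),$$

and, for $\zeta\neq0$, the image of $\operatorname{Cau}(\zeta)$ under $x\mapsto-1/x$ is $\operatorname{Cau}(-1/\zeta)$. It follows from (7.2) that the mixture

$$\mu_z:=\mathbb E\operatorname{Cau}(g(z))$$

solves (1.2) for the admissible pair $(W_z,N)$, where $W_z:=\Re w(z)+\mathsf C\,\Im w(z)$ and $\mathsf C$ is independent of $(w,N)$.

**Lemma 7.1.** *For Lebesgue-almost every $E\in\Sigma$, assumption (S) holds for $\mu_n:=\mu_{E+i/n}$ and $(W_n,N_n):=(W_{E+i/n},N)$. Moreover, the limit $\mu$ has support $\mathbb R$.*

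*Proof.* An analytic map of the upper half-plane into itself has finite vertical boundary limits almost everywhere. By Fubini's theorem, for almost every $E$, both $g(E+i/n)$ and $w(E+i/n)$ converge almost surely to finite limits. For such $E$, we have $(W_n,N)\to(W,N)$ in distribution for some real $W$, and $\mu_n$ converges weakly to a probability measure $\mu$ on $\mathbb R$. As in Section 2, $\mu$ solves the limiting equation. It remains to show that $\mu$ has full support.

Fix a countable dense subset $\mathcal V$ of $\operatorname{supp}V$. For all but countably many $E\in\Sigma$, there exist $v\in\mathcal V$ and $k\ge1$ with $\pi_{k+1}>0$ such that

$$E-v=2\sqrt k\cos\varphi,\qquad\text{with }\varphi/\pi\text{ irrational}.$$

With positive probability, independently of its potential, a vertex has exactly $k$ children and all of their subtrees are infinite. On this event, $N=k$ and $W=E-V$. Thus, $(E-v,k)$ belongs to the support of $(W,N)$.

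Take $X_1,\dots,X_k$ in (1.2) close to one common point of the support of $\mu$. We see that the closure of this support in $\mathbb R\cup\{\infty\}$ is mapped into itself by

$$x\mapsto-\frac1{E-v+kx}.$$

The normalized matrix of this map has trace $2\cos\varphi$. The map is therefore conjugate to an irrational rotation of the circle, and all of its forward orbits are dense. Hence, $\mu$ has support $\mathbb R$. In particular, it is not a point mass. $\square$

*Proof of Theorem 1.1.* By (1.1) and Fatou's theorem on Poisson integrals, the density of the absolutely continuous part of $\sigma$ is

$$f(E)=\lim_{\eta\downarrow0}\frac1\pi\,\mathbb E\,\Im G(E+i\eta) \tag{7.3}$$

for almost every $E$. Fix $E\in\Sigma$ for which both (7.3) and Lemma 7.1 hold. Put $\eta:=1/n$ and

$$P_\eta(x):=\frac{\eta}{\pi(x^2+\eta^2)}.$$

By the Poisson formula,

$$\frac1\pi\Im\frac{-1}{\zeta+i\eta}=\int P_\eta\,d\operatorname{Cau}(\zeta),\qquad\Im\zeta\ge0. \tag{7.4}$$

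Choose $D\ge3$ with $\pi_D>0$. Let $\alpha>0$ be the probability that the root has exactly $D$ children, all with infinite subtrees. Since $\Im G\ge0$, we may restrict the expectation in (7.3) to this event. By (7.1) and (7.4),

$$\frac1\pi\,\mathbb E\,\Im G(E+i\eta)\ge\alpha\,\mathbb E\,P_\eta(X_1+X_2+R_n),\qquad R_n:=E-V+X_3+\cdots+X_D,$$

where the $X_j$ are independent with law $\mu_n$. Along the subsequence in Lemma 6.1, the right-hand side is at least

$$\alpha c_0\,\mathbb E\int_IP_\eta(x+R_n)\,dx=\alpha c_0\,\mathbb P(\eta\mathsf C-R_n\in I).$$

The variables $R_n$ converge in distribution to a variable $R_\infty$. This limit has full support, because $D\ge3$ and $\mu$ has full support. Since $I$ is open, the portmanteau theorem gives

$$f(E)\ge\alpha c_0\,\mathbb P(-R_\infty\in I)>0.$$

For the Erdős–Rényi graph, $\pi$ is the Poisson$(c)$ distribution and $V=0$. Then $\Sigma=\mathbb R$, and the tree is supercritical exactly when $c>1$. For $c\le1$, the tree is almost surely one of countably many finite trees, so $\sigma_c$ is purely atomic. $\square$

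**8. Two further applications.** Consider first a Galton–Watson tree with offspring mean $m>1$, and let $0<\lambda<m$. Give conductance $\lambda^{-j}$ to every edge between depths $j$ and $j+1$. Let $\mathcal C$ be the effective conductance from the root to infinity. The question in [20] concerns unit conductances, that is, $\lambda=1$.

**Theorem 8.1.** *If the offspring distribution is not a point mass, then the law of $\mathcal C$, conditioned on survival, is absolutely continuous.*

*Proof.* On survival, $\mathcal C>0$ almost surely [18]. Let $N$ be the number of children of the root that have infinite subtrees. Conditionally on survival, the series and parallel laws give

$$\mathcal C\overset{\rm d}=\sum_{i=1}^N\frac{\mathcal C_i}{\lambda+\mathcal C_i},$$

with independent copies $\mathcal C_i$. Hence, $X:=-\sqrt\lambda/(\lambda+\mathcal C)$ solves (1.2) with $W=(\lambda+N)/\sqrt\lambda$, and $(W,N)$ is admissible.

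If $\mathcal C$ were a positive constant, then $N=\lambda+\mathcal C$ would be constant. This is not the case. If extinction is impossible, then $N$ has the offspring distribution. Otherwise, both $N=1$ and $N\ge2$ have positive probability. Theorem 1.2 now applies. $\square$

On a regular tree with an atomless potential, Theorem 4.1 also gives an upper bound. The law of the potential may be singular, and no modulus of continuity is required. The proof uses $L^2$-identities of the kind familiar from [15].

**Theorem 8.2.** *On the $(K+1)$-regular tree, with $K\ge2$, the density of states has a bounded density whenever $V$ is bounded and atomless.*

*Proof.* By Stieltjes inversion, it suffices to show that $\mathbb E\,\Im G(z)$ is bounded on the upper half-plane. Since $H$ is bounded, we only need to show that every sequence $z_n$ converging to a real number has a subsequence along which $\mathbb E\,\Im G(z_n)$ is bounded.

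Let $\mu_n:=\mu_{z_n}$ and $\eta:=\Im z_n$. Here, $N=K$ and $W_n=\Re z_n-V+\eta\mathsf C$. By (1.2),

$$\mu_n\{|x|>1/r\}\le\sup_y\mathbb P(|V-y|<r),$$

and the right-hand side tends to $0$ as $r\downarrow0$. So $(\mu_n)$ is tight. Every limit point solves (1.2) with an atomless $W$ and constant $N$, and is therefore atomless. Thus, (S) holds along a subsequence.

Let $q$ be the density of $W_n+X_1+\cdots+X_K$. Then $\mu_n$ has density $\rho(x)=x^{-2}q(-1/x)$. A change of variables gives $\|x\rho\|_{L^2}=\|q\|_{L^2}$ and $\|\rho\|_{L^2}=\|xq\|_{L^2}$. On the Fourier side,

$$\|\hat\rho\,'\|_{L^2}=\|\hat q\|_{L^2},\qquad\|\hat\rho\|_{L^2}=\|\hat q\,'\|_{L^2}. \tag{8.1}$$

Furthermore,

$$\hat q(t)=\mathbb E\big[e^{it(\Re z_n-V)}\big]\,e^{-\eta|t|}\,\hat\rho(t)^K.$$

In particular, $\hat q\in L^2$, and hence $\hat\rho\,'\in L^2$. Differentiating, we obtain

$$|\hat q\,'|\le C_1e^{-\eta|t|}|\hat\rho|^2+K|\hat\rho\,'|,$$

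with $C_1$ independent of $n$. Together with (8.1), this yields

$$\|\hat\rho\|_{L^2}\le(C_1+K)\,\big\|e^{-\eta|t|}\hat\rho^{\,2}\big\|_{L^2}<\infty.$$

Apply Theorem 4.1 with $\theta=1/(2(C_1+K))$. For large $n$,

$$\|\hat\rho\|_{L^2}\le(C_1+K)\sqrt{2t_0}+\tfrac12\|\hat\rho\|_{L^2}.$$

Hence, $\|\rho\|_{L^2}$ is bounded along the subsequence. Finally, by (7.1) and (7.4),

$$\frac1\pi\,\mathbb E\,\Im G(z_n)=\mathbb E\,P_\eta(\Re z_n-V+X_1+\cdots+X_{K+1})\le\|\rho*\rho\|_\infty\le\|\rho\|_{L^2}^2.\qquad\square$$
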